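# Stability exponents of prevalent dynamical systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we prove the conjecture of Goldhirsch, Sulem and Orszag (1987) that, for a generic dynamical system, the eigenvalues of the Jacobian of the $n$-th iterate grow at the rates given by the Lyapunov exponents. Genericity is understood as prevalence among the $C^r$ maps or vector fields of $\mathbb R^d$, $3\le r<\infty$. The conclusion holds almost everywhere for all compactly supported invariant measures at once. No hyperbolicity, mixing, entropy or invertibility condition is imposed. For flows, convergence holds along sampled times and outside a set of times of density zero, whereas it fails along all real times on an open set of vector fields. We further show that every $C^r$ map satisfies the conjecture for all its aperiodic measures after a small random change of coordinates.

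## 1 Introduction

A *stability matrix* is the Jacobian of an iterate of a dynamical system. For a smooth map $T$ of $\mathbb R^d$ and $n\in\mathbb N$, it is the product
$$DT^n(x)=DT(T^{n-1}x)\cdots DT(Tx)\,DT(x).\tag{1.1}$$
Write $\sigma_1\ge\dots\ge\sigma_d$ for the singular values of a matrix and $\lambda_1,\dots,\lambda_d$ for its eigenvalues, in order of nonincreasing modulus. If $\mu$ is a compactly supported invariant probability measure, the *Lyapunov exponents*
$$\chi_q(x)=\lim_{n\to\infty}\frac1n\log\sigma_q\big(DT^n(x)\big)\in[-\infty,\infty),\qquad q=1,\dots,d,\tag{1.2}$$
exist for $\mu$-a.e. $x$ (Furstenberg and Kesten (1960), Oseledets (1968)). The growth rates of the eigenvalues of (1.1) are called *stability exponents*. Goldhirsch, Sulem and Orszag (1987) argued, and tested numerically, that the two families of exponents generically coincide:
$$\lim_{n\to\infty}\frac1n\log\big|\lambda_q\big(DT^n(x)\big)\big|=\chi_q(x),\qquad q=1,\dots,d.\tag{1.3}$$
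In this paper, we establish (1.3) for prevalent maps and flows of finite smoothness, in any dimension.

Eigenvalues are not submultiplicative, and those of (1.1) change under nonlinear changes of coordinates. Their growth along stationary matrix products was also raised as a problem by Cohen (1988). For general products, the top exponent is known to be the *upper* limit in (1.3) (Avila and Bochi (2002) for $SL(2,\mathbb R)$, Morris (2012) in general). The limit itself need not exist, even over a Bernoulli shift or a Markov chain (Avila and Bochi (2002), Aoun and Sert (2021)). Over hyperbolic systems, Lyapunov exponents can be approximated by eigenvalues at suitably chosen periodic orbits (Kalinin (2011)), but this does not describe a given orbit at all large times.

Convergence has been proved under independence or strong decorrelation. For i.i.d. matrices, see Guivarc'h (1990) and Benoist and Quint (2016) in the strongly irreducible case, Akemann et al. (2014) and Reddy (2019) for isotropic ensembles, and Aoun and Sert (2021) under a second moment condition alone. Martínez Ramos (2025) treats the spectral radius of locally constant, strongly irreducible cocycles over equilibrium states of subshifts of finite type. To our knowledge, the last two are the strongest available results. Both rest on large deviation estimates, which a general invariant measure of a smooth map does not satisfy.

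We show that a single prevalent set of maps satisfies (1.3) almost everywhere for *every* compactly supported invariant measure (Theorem 3.1). We prove the analogous statement for differential equations, the original setting of the conjecture (Theorem 3.2). In addition, an arbitrary map satisfies (1.3) for all its aperiodic measures in almost every system of coordinates (Theorem 3.3).

As in the i.i.d. theory (Benoist and Quint (2016), Lemma 14.14; Aoun and Sert (2021)), the task is to show that the fast Oseledets space at $T^nx$ is not exponentially close to meeting the slow space at $x$. Such near-tangencies cannot be perturbed away, and the invariant measures change with the map. The proof therefore has two parts.

The first part involves no invariant measure. For a prevalent map, we show that *every* long orbit segment carries only boundedly many well-separated near-tangencies. We cut the segment into blocks, so that it is described by boundedly many variables, and we move different tangencies independently by infinitesimal changes of coordinates. This works however often the orbit revisits the support of the perturbation. Estimating the measure of bad parameters over discretized orbit data is an idea used for periodic points by Kaloshin and Hunt (2007), and our volume bound is a quantitative transversality estimate in the spirit of Yomdin (1983).

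The second part converts this count into almost sure convergence, using only stationarity. The delicate orbits are those that stay nearly periodic for very long times. For them, we show that a late near-tangency forces an early one.

Section 2 sets up the perturbations and two transversality conditions. Section 3 states the results, and Section 4 lists questions that remain. The proofs are collected in the appendices.

## 2 Framework and notation

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $^*$ for transposition, and $B_R$ for the closed ball of radius $R$ about the origin. We set $\log0=-\infty$ and $\|v\|_{C^s(U)}=\max_{i\le s}\sup_U\|D^iv\|$, omitting $U$ when $U=\mathbb R^d$. For nonzero subspaces, let
$$\alpha(E,F)=\min_{u\in E,\,|u|=1}\operatorname{dist}(u,F),\qquad \Delta(E,E')=\max_{u\in E,\,|u|=1}\operatorname{dist}(u,E').$$
On subspaces of equal dimension, $\Delta$ is the distance in norm between the orthogonal projections. Hence, if $\dim E=\dim E'$ and $\dim F=\dim F'$,
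$$\alpha(E',F')\le\alpha(E,F)+2\Delta(E,E')+\Delta(F,F').\tag{2.1}$$
An *invariant measure* always means a compactly supported invariant Borel probability measure. It is *aperiodic* if it gives zero mass to the set of periodic points.

### 2.1 Prevalence and random perturbations

Fix an integer $r\ge3$. Let $\mathcal C=C^r(\mathbb R^d,\mathbb R^d)$, with the topology of $C^r$ convergence on compact sets. A Borel set $\mathcal G\subseteq\mathcal C$ is *prevalent* if some compactly supported probability measure on $\mathcal C$ gives full mass to every translate of $\mathcal G$ (Hunt et al. (1992)). This is the infinite-dimensional counterpart of having full Lebesgue measure. Prevalent sets are dense and are closed under countable intersections.

We use the law of a random multiscale series. Choose $\psi\in C_c^\infty((-1,1)^d)$ with $\sum_{\mathbf n\in\mathbb Z^d}\psi(\cdot-\mathbf n)=1$, and a basis $\{\mathfrak a_\beta\}$ of the affine maps of $\mathbb R^d$. Let $\mathcal I$ be the set of triples $\iota=(J,\mathbf n,\beta)$, where $J\ge0$ is an integer called the *level* and $\mathbf n\in\mathbb Z^d$. Put
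$$e_\iota(x)=c_0\,2^{-(r+1)J}(\psi\,\mathfrak a_\beta)(2^Jx-\mathbf n),\qquad g_t=\sum_{\iota\in\mathcal I}t_\iota e_\iota.\tag{2.2}$$
The supports at each level have bounded overlap. So we can fix $c_0>0$ such that
$$\|g_t\|_{C^r}\le\tfrac14\sup_\iota|t_\iota|.\tag{2.3}$$
Let $\mathbb P$ be the product of the uniform laws on $\mathcal T=[-1,1]^{\mathcal I}$. The map $t\mapsto g_t$ is continuous from $\mathcal T$ to $\mathcal C$. Thus, a Borel set $\mathcal G$ is prevalent if $\mathbb P(f+g_t\in\mathcal G)=1$ for every $f\in\mathcal C$.

Given $f\in\mathcal C$, we consider three families of maps.

- **(M)** $T_t=f+g_t$.
- **(V)** $T_t$ is the time-$h$ map of the vector field $f+g_t$, where defined, for a fixed $h>0$.
- **(C)** $T_t=G_t\circ f\circ G_t^{-1}$, where $G_t=\mathrm{id}+g_t$ is a diffeomorphism by (2.3).

An *orbit segment in $B_R$* of a map $T$ is a finite sequence of points $x_i\in B_R$ with $x_{i+1}=T(x_i)$. When $T$ is a time-$h$ map, we also require the connecting arcs of the flow to lie in $B_R$. Along an orbit, we write $A_{i,j}=DT^{j-i}(x_i)$ for $i\le j$.

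### 2.2 Orbit strings and transversality conditions

**Definition 2.1.** Let $R,P,m\in\mathbb N$. An *$(R,P,m)$-string* of $T$ consists of an orbit segment $x_0,\dots,x_{Pm}$ in $B_R$, an integer $1\le k<d$, and subspaces $E_i,F_i$ of dimensions $k$ and $d-k$, with the following properties. Whenever $0\le i\le j\le Pm$ and $j-i\le m$,
$$A_{i,j}E_i\subseteq E_j,\qquad A_{i,j}F_i\subseteq F_j,\tag{2.4}$$
$$|A_{i,j}u|\ge e^{-Rm}|u|\quad(u\in E_i),\qquad |A_{i,j}^*u|\ge e^{-Rm}|u|\quad(u\in F_j^\perp).\tag{2.5}$$
For $K\in\mathbb N$, an index $0\le i<Pm$ is *$K$-tangential* if it has a *partner* $0\le j<Pm$, that is, an index with
$$|x_i-x_j|\ge e^{-m},\qquad\alpha(E_j,F_i)\le e^{-Km}.\tag{2.6}$$

The following conditions refer to orbits only, and not to measures.

**Condition (T1).** For every $R$ there is $K$ such that, for every $P$ and all sufficiently large $m$, no $(R,P,m)$-string has $20d^2P$ $K$-tangential indices whose points are at mutual distances at least $e^{-m}$.

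**Condition (T2).** Let $x$ be any periodic point, of minimal period $p$, and suppose $|\lambda_k(DT^p(x))|>|\lambda_{k+1}(DT^p(x))|$. Let $E$ and $F$ be the real spectral subspaces of $DT^p(x)$ for its first $k$ and its last $d-k$ eigenvalues. Then $DT^j(x)E\cap F=\{0\}$ for $0\le j<p$.

In (T1), it is essential that $K$ does not depend on $P$. The next two examples show what must be excluded from any positive result.

**Example 2.1.** Let a planar map exchange two points $x$ and $x'$, with
$$DT(x)=W=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad DT(x')=\operatorname{diag}(2,\tfrac12)\,W.$$
The Lyapunov exponents are $\pm\frac12\log2$. However, $DT^{2n+1}(x)=W\operatorname{diag}(2^n,2^{-n})$ has eigenvalues $\pm1$. So (1.3) does not hold for all maps.

**Example 2.2.** Let a planar vector field $f$, with flow $\varphi^s$, have a hyperbolic attracting cycle of period $s_*$ and exponents $0>\chi$. Fix any $x$ on the cycle, and let $F$ be the contracting eigenline of $D\varphi^{s_*}(x)$. A linear form with kernel $F$ attains its maximum over the cycle at some point $\varphi^{s_1}(x)$, and there $f(\varphi^{s_1}(x))\in F$.

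For $s=s_1+ns_*$, the matrix $A=D\varphi^s(x)$ is bounded, sends $f(x)$ into $F$, and satisfies $\|A|_F\|=O(e^{\chi s})$. Hence $\|A^2\|=O(e^{\chi s})$ and $|\lambda_1(A)|=O(e^{\chi s/2})$, although the top exponent is $0$. Hyperbolic cycles persist under perturbation. Therefore, convergence along all real times fails on a nonempty open set of vector fields.

## 3 Main results

We begin with maps. Critical points and exponents equal to $-\infty$ are allowed.

**Theorem 3.1.** *There is a prevalent set of maps $T\in\mathcal C$ such that, for every invariant measure $\mu$ of $T$, relation (1.3) holds for $\mu$-a.e. $x$.*

For a flow $\varphi^s$, let $\chi_q(x)=\lim_{s\to\infty}s^{-1}\log\sigma_q(D\varphi^s(x))$. By Example 2.2, some times must be left out.

**Theorem 3.2.** *Fix $h>0$. There is a prevalent set of vector fields $f\in\mathcal C$ with the following property. For every measure $\mu$ invariant under the flow of $f$, for $\mu$-a.e. $x$, and for $q=1,\dots,d$:*

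*(i) $\ (nh)^{-1}\log|\lambda_q(D\varphi^{nh}(x))|\to\chi_q(x)$ as $n\to\infty$;*

*(ii) for every $\varepsilon>0$, the set*
$$\Big\{s>0:\ \big|s^{-1}\log|\lambda_q(D\varphi^s(x))|-\chi_q(x)\big|>\varepsilon\Big\}\tag{3.1}$$
*has asymptotic Lebesgue density zero.*

Conservative and symmetric systems are not generic in $\mathcal C$. The next result covers them too, because it leaves the dynamics unchanged.

**Theorem 3.3.** *Let $f\in\mathcal C$ be arbitrary. For $\mathbb P$-a.e. $t$, the map $T=G_t\circ f\circ G_t^{-1}$ satisfies (1.3) almost everywhere with respect to each of its aperiodic invariant measures.*

All three theorems follow from one criterion.

**Theorem 3.4.** *Let $T$ be a map in $\mathcal C$, or the time-$h$ map of a vector field in $\mathcal C$. Let $\mu$ be invariant under the map or the flow, respectively. Suppose that (T1) holds, and that either (T2) holds or $\mu$ is aperiodic for $T$. Then (1.3) holds for $\mu$-a.e. $x$.*

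**Remark 3.1.** The exceptional systems in Theorems 3.1–3.3 do not depend on $\mu$. In particular, Theorems 3.1 and 3.2 apply to physical measures, which vary with the system, and to measures with zero entropy or zero exponents.

## 4 Conclusion and open problems

In this paper, we show that stability exponents equal Lyapunov exponents for prevalent $C^r$ systems, $3\le r<\infty$, and all their invariant measures. A uniform bound on the number of near-tangencies along orbit segments takes the place of the decorrelation hypotheses of earlier work.

Several questions remain. $(i)$ The proof uses three derivatives and the polynomial decay in frequency of the weights in (2.2). It does not give prevalence in $C^1$, $C^2$ or $C^\infty$. $(ii)$ One would like to prove (1.3) at Lebesgue-a.e. point in the basin of a singular physical measure. $(iii)$ Finite-dimensional families, such as the Hénon family in its usual coordinates, do not contain the perturbations we use and require another source of transversality.

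## A The multiplicative ergodic theorem

We need the following form of the Oseledets theorem for possibly singular matrices. Let $T$ be $C^2$ near a compact set $X$ with $T(X)\subseteq X$, and let $\mu$ be an ergodic invariant measure on $X$. Let $\Omega$ be the space of two-sided orbits $\omega=(x_i)_{i\in\mathbb Z}$ in $X$, with shift $\vartheta$. Let $\hat\mu$ be the natural extension of $\mu$ to $\Omega$, which is ergodic.

**Theorem A.1** (a consequence of Froyland et al. (2010) and Dragičević and Froyland (2018)). *Suppose $\chi_{k+1}<\chi^-<\chi^+<\chi_k$ for real numbers $\chi^\pm$. On an invariant set of full $\hat\mu$-measure, there are a measurable splitting $\mathbb R^d=E(\omega)\oplus F(\omega)$ with $\dim E=k$ and a measurable function $L\ge1$ with the following properties. Write $E_i,F_i,L_i$ for their values at $\vartheta^i\omega$, and $\Pi_i$ for the projection onto $E_i$ along $F_i$. For $i\le j$, one has $A_{i,j}E_i=E_j$, $A_{i,j}F_i\subseteq F_j$, and*
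$$|A_{i,j}u|\ge L_i^{-1}e^{\chi^+(j-i)}|u|\quad(u\in E_i),\qquad|A_{i,j}u|\le L_ie^{\chi^-(j-i)}|u|\quad(u\in F_i).\tag{A.1}$$
*Moreover,*
$$\|\Pi_i\|\le L_i,\qquad\|I-\Pi_i\|\le L_i,\qquad\max_{|i|\le n}L_i=e^{o(n)}\quad(n\to\infty).\tag{A.2}$$

The first reference provides the invariant splitting, and the second provides the tempered bounds. We write $\gamma=\chi^+-\chi^-$.

## B Proofs

**Proof of Theorem 3.4.** Let $X$ be the support of $\mu$. The set where (1.3) holds is Borel. By ergodic decomposition, we may therefore replace $\mu$ by a $T$-ergodic measure on $X$. Such a measure is either aperiodic or carried by one periodic orbit.

Fix $k$ with $\chi_k>\chi_{k+1}$, if there is one, and fix $\chi^\pm$ as in Theorem A.1. In Steps 1–4, we prove that
$$\alpha(E_n,F_0)\ge e^{-o(n)}\qquad\hat\mu\text{-a.s.}\tag{B.1}$$
All terms $o(\cdot)$ and all thresholds for "large" may depend on $\omega$.

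Suppose first that $\mu$ is carried by an orbit of period $p$. By (A.1), $E_0$ and $F_0$ are the spectral subspaces of $A_{0,p}$ that appear in (T2). Then $\alpha(E_n,F_0)$ is positive and periodic in $n$, which gives (B.1). So assume that $\mu$ is aperiodic. Almost surely, the points $x_i$, $i\in\mathbb Z$, are then distinct.

*Step 1: one scale.* Choose an integer $R\ge|\chi^+|+1$ with $X\subseteq B_R$, and take $K$ from (T1). Fix $0<\varepsilon\le\gamma$, and set
$$\delta=\frac{\varepsilon}{16K},\qquad P=\lceil1/\delta\rceil+1,\qquad N_1=20d^2P.$$
We claim that, for a.e. $\omega$ and all large real $n$, the set
$$\big\{i\in[0,n]:\ \alpha(E_j,F_i)\le e^{-\varepsilon n/8}\text{ for some }j\in[0,n]\big\}\tag{B.2}$$
does not contain $N_1$ indices whose points are at mutual distances at least $e^{-\delta n}$.

Let $m=\lceil\delta n\rceil$. Then $Pm>n$, $e^{-\delta n}\ge e^{-m}$, and $Km\le\varepsilon n/8$ for large $n$. We check that $(x_i,E_i,F_i)_{0\le i\le Pm}$ is an $(R,P,m)$-string.

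Let $u\in F_j^\perp$. We can write $\Pi_ju=A_{i,j}u_0$, with $u_0\in E_i$ and $|u_0|\le L_iL_je^{-\chi^+(j-i)}|u|$. Since
$$|u|^2=\langle u,\Pi_ju\rangle=\langle A_{i,j}^*u,u_0\rangle,$$
we get $|A_{i,j}^*u|\ge(L_iL_j)^{-1}e^{\chi^+(j-i)}|u|$. Together with (A.1) and (A.2), this proves (2.5) for large $m$.

Now let $i,j$ be as in (B.2), and suppose $|x_i-x_j|<e^{-m}$. Lemma C.1, with $l=\lfloor m/\Lambda\rfloor$, gives $\Delta(F_i,F_j)\le e^{-\gamma m/\Lambda+o(m)}$. By (2.1), $\alpha(E_j,F_j)$ is then exponentially small in $m$. For large $m$, this contradicts $\alpha(E_j,F_j)\ge L_j^{-1}\ge e^{-o(m)}$. Hence every index in (B.2) is $K$-tangential, and the claim follows from (T1).

*Step 2: windows.* For an integer interval $\mathcal J$ with at least two elements, define
$$\ell(\mathcal J)=\max\Big\{\#\mathcal J,\ \ \delta^{-1}\max_{i,j\in\mathcal J,\ i\ne j}\log\frac1{|x_i-x_j|}\Big\}.$$
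This quantity is finite and increases with $\mathcal J$. For $Q=2,4,8,\dots$, let $\mathcal B_Q$ be the set of $\omega$ such that
$$\alpha(E_n,F_0)\le e^{-\varepsilon n}\quad\text{for some integer $n$ with }\ \ell([-Q,Q])\le n\le\ell([-2Q,2Q]).$$
These ranges of $n$ are bounded and cover a half-line. It therefore suffices to show that a.e. $\omega$ lies in only finitely many $\mathcal B_Q$.

We first prove that there is a constant $N_2$ such that, for a.e. $\omega$ and all large $Q$,
$$\#\{0\le i<Q:\ \vartheta^i\omega\in\mathcal B_Q\}\le N_2.\tag{B.3}$$
Put $\ell^-=\ell([0,Q-1])\ge Q$ and $\ell^+=\ell([-2Q,3Q-1])$. Suppose $i$ is counted in (B.3). By monotonicity of $\ell$, the corresponding $n$ lies in $[\ell^-,\ell^+]$. So $j=i+n\le2n$ satisfies
$$\ell^-\le j\le2\ell^+,\qquad\alpha(E_j,F_i)\le e^{-\varepsilon j/2}.\tag{B.4}$$

Call $j$ a *witness* for $i\in[0,Q-1]$ if $\alpha(E_j,F_i)\le e^{-\varepsilon j/4}$. The points $x_0,\dots,x_{Q-1}$ are at mutual distances at least $e^{-\delta\ell^-}$. Hence Step 1, with $n=2s$, shows that for large $Q$,
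$$\text{for each real $s\ge\ell^-$, fewer than $N_1$ indices $i$ have a witness in $[s,2s]$.}\tag{B.5}$$

*Step 3: moving a witness to an earlier time.* Let $\Gamma=\max\{1,2\Lambda/\delta\}$, with $\Lambda$ as in Lemma C.1. We show that, for large $Q$, every $i$ counted in (B.3) has a witness in
$$[\ell^-,16\ell^-]\ \cup\ \big[\max\{\ell^-,\ell^+/\Gamma\},\,2\ell^+\big].\tag{B.6}$$
By (B.5), this proves (B.3) with $N_2=N_1(4+\lceil\log_2(2\Gamma)\rceil)$.

The index $j$ in (B.4) is a witness. If it is not in (B.6), then $16\ell^-<j<\ell^+/\Gamma$. In particular, $\ell^+>5Q$. By the definition of $\ell^+$, there are $-2Q\le i_1<i_2<3Q$ with
$$|x_{i_1}-x_{i_2}|=e^{-\delta\ell^+}\le e^{-2\Lambda j}.$$
Let $p=i_2-i_1<5Q$. For each integer $n\in[8Q,j]$, we have $n/2\le n-i_1\le2j$. Lemma C.1, applied to $i_1,i_2$ with $l=n-i_1$, gives
$$\Delta(E_n,E_{n+p})\le e^{o(Q)}e^{-\gamma n/2},$$
where the term $o(Q)$ is uniform in $i,j,n$.

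Choose $j'\in[8\ell^-,16\ell^-]$ with $j'\equiv j\pmod p$. Summing over $n=j',j'+p,\dots,j-p$, we obtain
$$\Delta(E_{j'},E_j)\le e^{o(Q)}e^{-\gamma j'/2}.$$
Recall that $\varepsilon\le\gamma$ and $8Q\le j'<j$. By (2.1) and (B.4), for large $Q$,
$$\alpha(E_{j'},F_i)\le e^{o(Q)}e^{-\varepsilon j'/2}\le e^{-\varepsilon j'/4}.$$
Thus $j'$ is a witness in (B.6), and (B.3) follows.

*Step 4: stationarity.* Let $\Omega_{Q_0}$ be the set where (B.3) holds for all dyadic $Q\ge Q_0$. For such $Q$, every orbit of $\vartheta$ visits $\mathcal B_Q\cap\Omega_{Q_0}$ at most $N_2$ times in $Q$ consecutive steps. To see this, apply (B.3) at the first visit. Integrating gives
$$\hat\mu(\mathcal B_Q\cap\Omega_{Q_0})\le N_2/Q,$$
which is summable over dyadic $Q$. By the Borel–Cantelli lemma, a.e. point of $\Omega_{Q_0}$ lies in only finitely many $\mathcal B_Q$. The sets $\Omega_{Q_0}$ increase to a set of full measure. Letting $\varepsilon\to0$ along a sequence proves (B.1).

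*Step 5: from angles to eigenvalues.* Write $A_{0,n}=A'+A''$, where $A'=A_{0,n}\Pi_0$. By (A.1) and (A.2), $\|A''\|\le L_0^2e^{\chi^-n}$.

The matrix $A'$ has range $E_n$ and kernel $F_0$. By (B.1), for large $n$, $\mathbb R^d=E_n\oplus F_0$ is an $A'$-invariant splitting whose projections have norms $e^{o(n)}$. For $u\in E_n$, we have $|\Pi_0u|\ge\operatorname{dist}(u,F_0)$, and so
$$|A'u|\ge L_0^{-1}e^{\chi^+n}\alpha(E_n,F_0)|u|\ge e^{\chi^+n-o(n)}|u|.$$
Let $c=(\chi^++\chi^-)/2$. For large $n$, the matrix $A'$ thus has exactly $k$ eigenvalues outside the circle $|\zeta|=e^{cn}$. On that circle,
$$\|(\zeta I-A')^{-1}\|\le e^{-cn+o(n)}.$$
Since $\chi^-<c$, no matrix $A'+\theta A''$ with $0\le\theta\le1$ has an eigenvalue on the circle. By continuity of the spectrum,
$$|\lambda_k(A_{0,n})|>e^{cn}>|\lambda_{k+1}(A_{0,n})|.$$

We can choose $\chi^\pm$ so that $c$ is any rational number in $(\chi_{k+1},\chi_k)$. Hence, almost surely, at every gap of the spectrum,
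$$\liminf_n\frac1n\log|\lambda_k(A_{0,n})|\ge\chi_k,\qquad\limsup_n\frac1n\log|\lambda_{k+1}(A_{0,n})|\le\chi_{k+1}.$$
The first inequality also holds for $k=d$, since $|\lambda_d|\ge\sigma_d$. The second holds for $k=0$, since $|\lambda_1|\le\sigma_1$. Applying these bounds at the two ends of each maximal group of equal exponents gives (1.3). $\square$

The remaining theorems rest on two propositions, which verify (T1) and (T2).

**Proposition B.1.** *For every $f\in\mathcal C$, in each of the settings (M), (V) and (C), the map $T_t$ satisfies (T1) for $\mathbb P$-a.e. $t$. Moreover, (T1) defines a Borel set of maps and, for flows, a Borel set of pairs $(h,f)$.*

*Proof.* Fix $R,K,P,m$. The data of a string range over a compact set, and all the requirements in (2.4)–(2.6) and in the separation condition are closed. Hence the maps, or the pairs $(h,f)$, that have a string of the kind forbidden in (T1) form a closed set. This proves the last assertion.

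Let $\mathcal E_m\subseteq\mathcal T$ be the corresponding closed set of parameters. By the Borel–Cantelli lemma, it suffices to find $K$, independent of $P$, such that $\sum_m\mathbb P(\mathcal E_m)<\infty$.

Changing $f$ outside $B_{R+1}$ does not affect the strings, so we assume that $f$ has compact support. Below, the constants $C,C_0,C_1$ may depend on $f,R,d,r,h$ and on the fixed cutoff functions, but **not on $K$, $P$ or $m$**. The estimates hold for $m$ above a threshold that may depend on $P$.

*Step 1: selecting tangencies.* Let $t\in\mathcal E_m$, write $T=T_t$, and take a forbidden string. Choose one partner for each of its $20d^2P$ separated tangential indices. The open balls of radius $e^{-m}/2$ about the corresponding tangential points are disjoint.

Discard the indices whose balls contain one of $x_0,x_m,\dots,x_{Pm}$. At least $18d^2P$ remain. Draw an arrow from $i$ to $i'$ if the partner point of $i$ lies in the ball about $x_{i'}$. At most one arrow leaves each vertex, and there are no loops, by (2.6). Every subgraph therefore has a vertex of degree at most two, so the graph is $3$-colorable.

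Taking the largest color class, we obtain $N=6d^2P$ indices $i_a$, with partners $j_a$, such that
$$\text{the balls about }x_{i_1},\dots,x_{i_N}\text{ contain no }x_{j_a}\text{ and no }x_{bm}\quad(1\le a\le N,\ 0\le b\le P).\tag{B.7}$$

*Step 2: the equations.* For each block $0\le b<P$, introduce three variables: a point $\xi_b\in[-R,R]^d$, a $d\times k$ matrix $U_b$, and a $k\times d$ matrix $S_b$. The matrix entries range over $[-1,1]$. For $i=bm+l$ with $0\le l<m$, put
$$U^{(i)}=DT_t^{\,l}(\xi_b)\,U_b,\qquad S^{(i)}=S_b\,DT_t^{\,m-l}\big(T_t^{\,l}(\xi_b)\big).$$
For each $a$, introduce also $c_a\in[-1,1]^k$, with one designated coordinate fixed at $1$. Let $z$ collect the free coordinates of all the $\xi_b/R$, $U_b$, $S_b$ and $c_a$. Define
$$\Phi(t,z)=\big(S^{(i_a)}U^{(j_a)}c_a\big)_{a=1,\dots,N}\in\mathbb R^\nu,\qquad\nu=Nk.$$
The number of coordinates of $z$ is $\nu'=P(d+2dk)+N(k-1)$. Since $P(d+2dk)\le N/2$,
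$$\nu-\nu'\ge N/2\ge\nu/(2d).\tag{B.8}$$
The function $\Phi$ is determined by $k$, the pairs $(i_a,j_a)$ and the designated coordinates. So there are at most $d(dP^2m^2)^N$ such functions.

We regard $\Phi$ as a function of $z$ and of the coordinates $(t_\iota)_{\iota\in\mathcal I_J}$. Here $\mathcal I_J$ is as in Lemma C.2, and $J$ is chosen in Step 3. By Lemma C.2$(i)$ and the chain rule, the derivatives of orders one to three of $T_t^{\,l}(x)$, $l\le m$, in these coordinates and in $x$ are bounded by $e^{Cm}$. Hence, uniformly in $J$, $t$ and $z$,
$$\|D\Phi\|\le e^{Cm},\qquad\|D^2\Phi\|\le e^{Cm}.\tag{B.9}$$

The string determines a value of $z$ as follows. Take $\xi_b=x_{bm}$. Let the columns of $U_b$ be an orthonormal basis of $E_{bm}$, and let the rows of $S_b$ be an orthonormal basis of $F_{(b+1)m}^\perp$. By (2.4) and (2.5), $U^{(j)}$ has range $E_j$, $S^{(i)}$ vanishes on $F_i$, and
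$$|U^{(j)}y|\ge e^{-Rm}|y|,\qquad|(S^{(i)})^*y|\ge e^{-Rm}|y|,\qquad y\in\mathbb R^k.\tag{B.10}$$
Choose $c_a$, and its designated coordinate, so that $u_a=U^{(j_a)}c_a$ spans a line attaining $\alpha(E_{j_a},F_{i_a})$. Then $e^{-Rm}\le|u_a|\le e^{Cm}$, and (2.6) gives
$$|\Phi(t,z)|\le e^{(C-K)m}.\tag{B.11}$$

*Step 3: transversality.* Keep this $z$ fixed. Let $T^\theta(x)$ be any family that is $C^2$ in $(\theta,x)$, with $T^0=T$, and let $\dot T=\partial_\theta T^\theta|_{\theta=0}$. Replace $T_t$ by $T^\theta$ in the definition of $\Phi$.

Within each block, the variations of the orbit start from zero and satisfy
$$\dot x_{i+1}=DT(x_i)\dot x_i+\dot T(x_i).$$
The variation of the $i$-th Jacobian is $D\dot T(x_i)+D^2T(x_i)\dot x_i$. Therefore the variation of $\Phi$ is a linear expression $\mathcal L(\dot T)$, with
$$|\mathcal L(\dot T)|\le e^{Cm}\max_{0\le i<Pm}\big(|\dot T(x_i)|+\|D\dot T(x_i)\|\big).\tag{B.12}$$

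Let $y=(y_1,\dots,y_N)\in\mathbb R^\nu$. By (B.10), there are $v_a\in\mathbb R^d$ with $S^{(i_a)}v_a=-y_a$ and $|v_a|\le e^{Rm}|y_a|$. Put $M_a=v_au_a^*/|u_a|^2$. Then
$$-S^{(i_a)}M_au_a=y_a,\qquad\|M_a\|\le e^{2Rm}|y|.$$
Fix $\psi_0\in C_c^\infty(\{|x|<1/2\})$ with $\psi_0(0)=1$, and define
$$w(x)=\sum_{a=1}^N\psi_0\big(e^m(x-x_{i_a})\big)\,M_a(x-x_{i_a}).$$
The summands have disjoint supports, so $\|w\|_{C^3}\le e^{Cm}|y|$.

For small $\theta$, let $H_\theta=\mathrm{id}+\theta w$ and $T^\theta=H_\theta\circ T\circ H_\theta^{-1}$. By (B.7), $H_\theta$ is the identity near every $x_{bm}$ and every $x_{j_a}$. It also fixes $x_{i_a}$, where its derivative is $I+\theta M_a$.

In the iterates of $T^\theta$, all intermediate factors $H_\theta$ cancel. Thus $U^{(j_a)}$ is unchanged, while $S^{(i_a)}$ becomes $S^{(i_a)}(I+\theta M_a)^{-1}$. Differentiating at $\theta=0$, we get
$$\mathcal L(w\circ T-DT\,w)=y.\tag{B.13}$$

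Apply Lemma C.2$(ii)$ with $J=\lceil C_0m\rceil$. If $C_0$ is large enough, then (B.12) and (B.13) give $\tau\in\mathbb R^{\mathcal I_J}$ with
$$|\tau|\le e^{Cm}|y|,\qquad|\partial_t\Phi(t,z)\,\tau-y|\le|y|/2.$$
Consequently, $|(\partial_t\Phi)^*y|\,|\tau|\ge\langle y,\partial_t\Phi\,\tau\rangle\ge|y|^2/2$, and hence
$$|\partial_t\Phi(t,z)^*y|\ge e^{-Cm}|y|,\qquad y\in\mathbb R^\nu.\tag{B.14}$$

*Step 4: the probability estimate.* Take $C_1$ larger than the constants in (B.9), (B.11) and (B.14), and such that $\#\mathcal I_J\le e^{C_1m}$. Choose an integer
$$K\ge C_1+2d(10C_1+1).$$
This choice does not depend on $P$.

Freeze the coordinates of $t$ outside $\mathcal I_J$. Apply Lemma C.3 to each of the functions $\Phi$, with $M=e^{C_1m}$ and $\eta=e^{(C_1-K)m}$. By (B.8), each contributes conditional probability at most
$$C_\nu\exp\Big(10C_1\nu m-\frac{(K-C_1)\nu m}{2d}\Big)\le C_\nu e^{-m}.$$
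By Fubini's theorem, $\mathbb P(\mathcal E_m)=O(m^{2N}e^{-m})$ for each fixed $P$. This is summable in $m$. $\square$

The second proposition is a transversality argument of Kupka–Smale type.

**Proposition B.2.** *(i) There is a Borel set $\mathcal N\subseteq\mathcal C$ such that every map outside $\mathcal N$ satisfies (T2), and $\mathbb P(f+g_t\in\mathcal N)=0$ for every $f$.*

*(ii) Let $\mathcal N_h$ be the set of vector fields that have a nonconstant closed orbit with period in $h\mathbb Q$. Outside $\mathcal N_h$, the time-$h$ map satisfies (T2). The set $\{(h,f):f\in\mathcal N_h\}$ is Borel, and $\mathbb P(f+g_t\in\mathcal N_h)=0$ for all $f$ and $h$.*

*Proof.* $(i)$ Fix $p$. For a tuple $(A_0,\dots,A_{p-1})$ of $d\times d$ matrices, let $Y_j=A_{j-1}\cdots A_0$. On invertible tuples, $(Y_1,\dots,Y_p)$ are analytic coordinates.

Consider the open set of invertible tuples with $|\lambda_k(Y_p)|>|\lambda_{k+1}(Y_p)|$. There, the spectral projection $\Pi$ of $Y_p$ onto $E$ along $F$ is analytic. For $0<j<p$, we have $Y_jE\cap F\ne\{0\}$ exactly when
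$$\det(\Pi Y_j\Pi+I-\Pi)=0.\tag{B.15}$$
For fixed $Y_p$, the left side is a polynomial in $Y_j$ that equals $1$ at $Y_j=I$. So it vanishes on no open set. Each of its zeros has finite order, and is thus a regular zero of the function or of one of its partial derivatives.

Let $\Sigma_p$ consist of the tuples that contain a singular matrix or satisfy (B.15) for some $k,j$. By the above, $\Sigma_p$ is $\sigma$-compact and is covered by countably many smooth hypersurfaces. Let $\mathcal N$ be the set of maps that have, for some $p$, an orbit of minimal period $p$ whose tuple of Jacobians lies in $\Sigma_p$. This is an $F_\sigma$ set, and (T2) holds outside it.

Fix $R,J$, and freeze the coordinates of $t$ outside $\mathcal I_J$. Consider points $x_0,\dots,x_{p-1}$ in the interior of $B_R$ at mutual distances greater than $2\sqrt d\,2^{-J}$. Combinations of the $e_\iota$, $\iota\in\mathcal I_J$, can equal arbitrary affine maps near these points, independently of one another. Hence
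$$(t,x_0,\dots,x_{p-1})\longmapsto\big(T_t(x_i)-x_{i+1},\ DT_t(x_i)\big)_{i\in\mathbb Z/p\mathbb Z}$$
is a submersion. The preimage of $\{0\}\times\Sigma_p$ is covered by countably many $C^1$ manifolds of dimension $\#\mathcal I_J-1$. Its projection to $\mathbb R^{\mathcal I_J}$ is therefore null. Fubini's theorem and a union over $p,R,J$ prove $(i)$.

$(ii)$ We have $f\in\mathcal N_h$ exactly when $\varphi^{ph}(x)=x$ and $f(x)\ne0$ for some $p$ and $x$. This is an $F_\sigma$ condition on $(h,f)$. Outside $\mathcal N_h$, all periodic points of the time-$h$ map are fixed points, for which (T2) is trivial.

Suppose $f+g_t$ has a nonconstant closed orbit of minimal period $s_0\in h\mathbb Q$. The orbit meets, at some point $x$, a hyperplane $\mathcal H$ on which one coordinate takes a fixed rational value. The variation of $\varphi^{s_0}(x)$ under a perturbation $v$ of the field is
$$\int_0^{s_0}D\varphi^{s_0-s}(\varphi^sx)\,v(\varphi^sx)\,ds.\tag{B.16}$$
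The orbit is an embedded circle. So $s\mapsto v(\varphi^sx)$ can be any continuous function vanishing at $0$ and $s_0$, and (B.16) is onto $\mathbb R^d$. Finite combinations of the $e_\iota$ approximate continuous fields uniformly on the orbit. Thus (B.16) is already onto on the span of $\{e_\iota:\iota\in\mathcal I'\}$ for some finite $\mathcal I'$.

Now fix $s_0$, $\mathcal H$ and $\mathcal I'$, and freeze the other coordinates of $t$. Consider $(t,x)\mapsto\varphi^{s_0}(x)-x$ on its open domain in $\mathbb R^{\mathcal I'}\times\mathcal H$. Its regular zeros form a manifold of dimension $\#\mathcal I'-1$, whose projection to $\mathbb R^{\mathcal I'}$ is null. There are countably many triples $(s_0,\mathcal H,\mathcal I')$, so Fubini's theorem completes the proof. $\square$

**Proof of Theorem 3.1.** By Propositions B.1 and B.2$(i)$, the maps outside $\mathcal N$ that satisfy (T1) form a prevalent Borel set. Theorem 3.4 applies to each of them and to each of its invariant measures. $\square$

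**Proof of Theorem 3.2.** Let $\mathcal A$ be the set of pairs $(h',f)$ such that $f\notin\mathcal N_{h'}$ and the time-$h'$ map of $f$ satisfies (T1). By Propositions B.1 and B.2$(ii)$, $\mathcal A$ is Borel, and $\mathbb P((h',f+g_t)\in\mathcal A)=1$ for all $h'$ and $f$. By Fubini's theorem, the Borel set
$$\big\{f:\ (h,f)\in\mathcal A,\ \text{ and }(h',f)\in\mathcal A\text{ for a.e. }h'\in[1,2]\big\}$$
is prevalent. Take $f$ in this set, and let $\mu$ be invariant under its flow.

Statement $(i)$ follows from Theorem 3.4. By the same theorem and Fubini's theorem, for $\mu$-a.e. $x$, statement $(i)$ also holds with $h$ replaced by a.e. $h'\in[1,2]$. Fix such an $x$, and let $\mathcal S$ be the set (3.1). By bounded convergence,
$$n^{-1}\operatorname{Leb}(\mathcal S\cap[n,2n])=\operatorname{Leb}\{h'\in[1,2]:nh'\in\mathcal S\}\longrightarrow0.$$
Summing over dyadic intervals proves $(ii)$. $\square$

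**Proof of Theorem 3.3.** Combine Proposition B.1, in setting (C), with the aperiodic case of Theorem 3.4. $\square$

## C Auxiliary lemmas

The first lemma is a version of the Hölder continuity of Oseledets spaces (Brin (2001), Dragičević and Froyland (2018)). We prove it in the form used above.

**Lemma C.1.** *In the setting of Theorem A.1, there is a constant $\Lambda\ge1$ with the following property. If $l\ge1$ and $|x_i-x_j|\le e^{-\Lambda l}$, then*
$$\max\big\{\Delta(F_i,F_j),\ \Delta(E_{i+l},E_{j+l})\big\}\le3\bar L^3e^{-\gamma l},\qquad\bar L=\max\{L_i,L_j\}.$$

*Proof.* Let $\Theta\ge2$ bound $\|DT\|$ and the Lipschitz constants of $T$ and $DT$ on $X$. Choose $\Lambda\ge1$ with $\Theta^3e^{-\Lambda}\le e^{\chi^-}$. Write $A=A_{i,i+l}$ and $\tilde A=A_{j,j+l}$. Telescoping gives
$$\|A-\tilde A\|\le l\,\Theta^{2l}|x_i-x_j|\le e^{\chi^-l}.$$

For a unit vector $u\in F_i$, relations (A.1) and (A.2) yield
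$$\bar L^{-1}e^{\chi^+l}|\Pi_ju|\le|\tilde A\Pi_ju|\le|\tilde Au|+|\tilde A(I-\Pi_j)u|\le3\bar L^2e^{\chi^-l}.$$
Since $\operatorname{dist}(u,F_j)\le|\Pi_ju|$, the first bound follows.

A unit vector of $E_{i+l}$ has the form $Au$, with $u\in E_i$ and $|u|\le\bar Le^{-\chi^+l}$. The vector $\tilde A\Pi_ju$ lies in $E_{j+l}$, and
$$|Au-\tilde A\Pi_ju|\le|(A-\tilde A)u|+|\tilde A(I-\Pi_j)u|\le2\bar L^2e^{\chi^-l}|u|.$$
This gives the second bound. $\square$

The next lemma shows that the series (2.2) can imitate any infinitesimal change of coordinates, at a cost polynomial in the accuracy. For fixed $R$, let $\mathcal I_J$ be the set of indices of level $J$ whose cubes $2^{-J}(\mathbf n+[-1,1]^d)$ meet $B_{R+1}$.

**Lemma C.2.** *Let $f\in\mathcal C$ have compact support. In each of the settings (M), (V) and (C), there is a constant $C$ such that the following holds for all $J\ge0$ and $t\in\mathcal T$.*

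*(i) $\#\mathcal I_J\le C2^{dJ}$. As a function of $x\in\mathbb R^d$ and $(t_\iota)_{\iota\in\mathcal I_J}$, $T_t(x)$ is $C^3$, and its derivatives of orders one to three have norms at most $C$.*

*(ii) For every $w\in C_c^\infty(\mathbb R^d,\mathbb R^d)$, there is $\tau\in\mathbb R^{\mathcal I_J}$ with $|\tau|\le C2^{(r+d+1)J}\|w\|_{C^3}$ such that*
$$W=\partial_tT_t\,\tau-(w\circ T_t-DT_t\,w)$$
*satisfies $|W(x)|+\|DW(x)\|\le C2^{-J}\|w\|_{C^3}$ whenever $x,T_t(x)$ is an orbit segment in $B_R$.*

*Proof.* $(i)$ The bound on $\#\mathcal I_J$ is immediate. The function $g_t(x)$ is linear in $t$, and (2.3) gives $\|g_\tau\|_{C^3}\le|\tau|/4$. So its joint derivatives of orders one to three are bounded independently of $J$. This settles (M). For (V), apply Gronwall's inequality to the variational equations of the field $(t,x)\mapsto(0,f(x)+g_t(x))$. For (C), apply the inverse function theorem to $(t,x)\mapsto(t,G_t(x))$, and then the chain rule.

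$(ii)$ Let $\mathcal Dv$ be the derivative of $T_t$ at $\theta=0$ when $g_t$ is replaced by $g_t+\theta v$. Thus $\partial_tT_t\,\tau=\mathcal Dg_\tau$. In each setting, we exhibit a field $v$ such that
$$\mathcal Dv=w\circ T_t-DT_t\,w,\qquad\|v\|_{C^2}\le C\|w\|_{C^3}.\tag{C.1}$$

- In (M), $\mathcal Dv=v$. Take $v=w\circ T_t-DT_t\,w$.
- In (V), $\mathcal Dv(x)$ is given by (B.16) with $s_0=h$. Put $f_t=f+g_t$, and take $v=Dw\,f_t-Df_t\,w$. The integrand in (B.16) is then $\frac{d}{ds}\big[D\varphi^{h-s}(\varphi^sx)\,w(\varphi^sx)\big]$.
- In (C), $\mathcal Dv=(v\circ G_t^{-1})\circ T_t-DT_t\,(v\circ G_t^{-1})$. Take $v=w\circ G_t$.

The same formulas show that, at the points $x$ in the statement and for any $C^1$ field $v'$,
$$|\mathcal Dv'(x)|+\|D(\mathcal Dv')(x)\|\le C\|v'\|_{C^1(B_{R+1})}.\tag{C.2}$$

Let $v_{\mathbf n}$ be the first-order Taylor polynomial of $v$ at $2^{-J}\mathbf n$. Define $\tau$ by
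$$g_\tau(x)=\sum_{\mathbf n}\psi(2^Jx-\mathbf n)\,v_{\mathbf n}(x),$$
where the sum runs over the $\mathbf n$ that occur in $\mathcal I_J$. Each coordinate of $\tau$ is at most $C2^{(r+1)J}\|v\|_{C^1}$ in absolute value, which gives the bound on $|\tau|$.

On the $\mathbf n$-th cube, we have $|v-v_{\mathbf n}|\le C4^{-J}\|v\|_{C^2}$ and $\|Dv-Dv_{\mathbf n}\|\le C2^{-J}\|v\|_{C^2}$. The cutoffs sum to one near $B_{R+1}$, so
$$\|v-g_\tau\|_{C^1(B_{R+1})}\le C2^{-J}\|v\|_{C^2}.$$
Since $W=\mathcal D(g_\tau-v)$, the claim follows from (C.1) and (C.2). $\square$

In the last lemma, the point is that the exponent of $nM$ is linear in $\nu$.

**Lemma C.3.** *Let $\nu'<\nu$, $M\ge1$ and $0<\eta\le1$. Let $\Phi:[-1,1]^n\times[-1,1]^{\nu'}\to\mathbb R^\nu$ be $C^2$, with $\|D\Phi\|\le M$ and $\|D^2\Phi\|\le M$. Let $Z$ be the set of $t\in[-1,1]^n$ for which some $z$ satisfies*
$$|\Phi(t,z)|\le\eta,\qquad|\partial_t\Phi(t,z)^*y|\ge|y|/M\quad\text{for all }y\in\mathbb R^\nu.\tag{C.3}$$
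*Then the normalized Lebesgue measure of $Z$ is at most $C_\nu(nM)^{5\nu}\eta^{\nu-\nu'}$, where $C_\nu$ depends only on $\nu$.*

*Proof.* We may assume $\nu\le n$, since otherwise $Z$ is empty. At a point satisfying (C.3), choose $\nu$ columns of $\partial_t\Phi$ that form a matrix $V$ with maximal $|\det V|$. By Cramer's rule, $\partial_t\Phi=VY$, where the entries of $Y$ lie in $[-1,1]$. Thus $\|Y\|\le n$, and (C.3) gives $\|V^{-1}\|\le nM$.

There are at most $n^\nu$ choices of columns. Fix one, freeze the remaining coordinates of $t$, and consider only the points $(t,z)$ that satisfy (C.3) and $\|V^{-1}\|\le nM$ for this choice.

Let $\rho=(2nM^2)^{-1}$. Divide $[-1,1]^\nu\times[-1,1]^{\nu'}$ into products of cubes of diameters at most $\rho$ and $\rho\eta$. At most $C_\nu(nM^2)^{2\nu}\eta^{-\nu'}$ such boxes are needed. If two of the points under consideration, $(t,z)$ and $(t',z')$, lie in the same box, then Taylor's formula gives
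$$\frac{|t-t'|}{2nM}\le\Big(\frac1{nM}-M\rho\Big)|t-t'|\le|\Phi(t',z)-\Phi(t,z)|\le2\eta+M\rho\eta\le3\eta.$$
So each box contributes a set of values of $t$ whose $\nu$-dimensional measure is at most $(12nM\eta)^\nu$. Sum over the boxes, integrate over the frozen coordinates, and sum over the choices of columns. $\square$
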